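# Weyl's law without the logarithm, and two-term asymptotics on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every open set of finite measure in $\mathbb R^n$, $n\ge2$, the remainder in the Dirichlet Weyl law is bounded by a dimensional constant times the Weyl term of a boundary layer one wavelength thick. This removes the logarithm from Courant's estimate of 1920. The method also gives the sharp remainder in Ramacher's reduced Weyl law for pseudodifferential operators. We then extend Ivrii's two-term law to Lipschitz domains, for Dirichlet and Neumann conditions. As a consequence, and with no dynamical hypothesis, Pólya's inequalities hold for all but finitely many eigenvalues of every bounded Lipschitz domain.

## 1. Introduction

Let $n\ge2$ and $c_n=(2\pi)^{-n}|B^n|$. For an open set $\Omega\subset\mathbb R^n$ put $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\Omega_r=\{x\in\Omega:d(x)<r\}$. Let $N_D(k)$ and $N_N(k)$ count the Dirichlet and Neumann eigenvalues of $-\Delta$ below $k^2$. Weyl conjectured that
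$$N_{D/N}(k)=c_n|\Omega|k^n\mp\tfrac14c_{n-1}|\partial\Omega|k^{n-1}+o(k^{n-1}).\tag{1.1}$$

### Previous results

*Regular boundaries.* For smooth domains Seeley [Se] obtained the remainder $O(k^{n-1})$. Ivrii [I1] proved (1.1) when periodic billiard orbits have measure zero. Safarov analysed the contribution of periodic orbits; see [SV]. According to the account in [FL], Bronstein and Ivrii [BI] lower the regularity needed for (1.1) to a $C^1$ Dini condition.

*Rough boundaries.* The best general bound I know is that of Netrusov and Safarov [NS, Theorem 1.8]:
$$\big|N_D(k)-c_n|\Omega|k^n\big|\le C_nk^{n-1}\int_0^k|\Omega_{1/t}|\,dt .$$
For Lipschitz domains, and whenever $|\Omega_r|=O(r)$, this is Courant's $O(k^{n-1}\log k)$ [C]; see also [La, JL]. Frank and Larson [FL] proved two-term asymptotics on Lipschitz domains for Riesz means of every positive order. The counting function is the excluded endpoint.

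*Pseudodifferential operators.* If the $r$-neighbourhood of $\partial\Omega$ has volume $O(r)$, Ramacher [R], extending work of Levendorskii, obtained the remainder $O(k^{n-1/2+\varepsilon})$ in each isotypic component of a finite symmetry group. Ivrii [I2] treated fractional Laplacians on smooth domains. The introduction of [R] credits Bronstein and Ivrii with sharp remainders for differential operators under the volume condition. To my knowledge their sharp results need more boundary regularity.

*Pólya's conjecture* asserts that $N_D(k)\le c_n|\Omega|k^n\le N_N(k)$ for all $k$. It is known for special classes such as tiling domains and balls; see [HJLW] for references. Jiang and Lin [JL] prove the Dirichlet inequality up to an $\varepsilon$-loss above an explicit threshold. For simply connected planar domains a proof has been announced by Tang and Wang [TW], and Baur [Ba] derived from their method an exact formula for the planar remainder.

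### New results

**Theorem A.** *There is $C_n$ such that for every open $\Omega\subset\mathbb R^n$ of finite measure and every $k>0$,*
$$\big|N_D(k)-c_n|\Omega|k^n\big|\le C_n\,k^n|\Omega_{1/k}|,\qquad N_D(k)\le c_n|\Omega|k^n+C_n\operatorname{Per}(\Omega)\,k^{n-1}.$$

Here Per is the distributional perimeter. The next theorem is the sharp form of the main theorem of [R].

**Theorem B.** *Let $G\subset O(n)$ be finite, and let $\Omega$ be a bounded $G$-invariant open set with $|\Omega_r|=O(r)$. Let $A_0$ be a symmetric classical pseudodifferential operator of order $2m>0$ with principal symbol $a_{2m}$. Assume that $A_0$ commutes with $G$ and that $(A_0u,u)\ge c\|u\|_{H^m}^2$ on $C_c^\infty(\Omega)$. Let $N_\chi(\lambda)$ count the eigenvalues $\le\lambda$ of its Friedrichs extension in the isotypic component of an irreducible character $\chi$ of degree $d_\chi$. Then*
$$N_\chi(\lambda)=\frac{d_\chi^2}{|G|}\,(2\pi)^{-n}\big|\{(x,\xi)\in\Omega\times\mathbb R^n:a_{2m}<\lambda\}\big|+O(\lambda^{(n-1)/2m}).$$

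Now let $\Omega$ be bounded and Lipschitz, with outer normal $\nu$, and put $S\Omega=\Omega\times S^{n-1}$. By the area formula, almost every line meets $\partial\Omega$ in finitely many points, all of them transversal points of differentiability. So the billiard map is defined almost everywhere on inward directions, and it preserves the finite measure $|\theta\cdot\nu|\,dS\,d\theta$. By Poincaré recurrence almost every orbit has infinite length. Hence the billiard flow $\Phi_t$ is defined almost everywhere on $S\Omega$ and preserves $dx\,d\theta$.

Let $q\le\infty$ be the least period under the billiard map, and let $\varpi(\Omega)$ be the mean of $1/q$ for the normalized invariant measure. Period 1 is impossible and period 2 requires normal incidence, so $\varpi\le1/3$.

**Theorem C.** *For every bounded Lipschitz domain,*
$$\limsup_{k\to\infty}\left|\frac{N_{D/N}(k)-c_n|\Omega|k^n}{c_{n-1}|\partial\Omega|\,k^{n-1}}\pm\frac14\right|\le\frac{\varpi(\Omega)}2\le\frac16 .$$
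*In particular, (1.1) holds if periodic orbits have measure zero.*

**Corollary D.** *For every bounded Lipschitz domain, every $\gamma<1/12$ and all large $k$,*
$$N_D(k)+\gamma c_{n-1}|\partial\Omega|k^{n-1}\le c_n|\Omega|k^n\le N_N(k)-\gamma c_{n-1}|\partial\Omega|k^{n-1}.$$

The corollary also shows that the order of the remainders in Theorems A and B cannot be improved. I do not prove that $\varpi=0$, which is open even for smooth domains. The threshold in Corollary D is not effective.

Sections 2–3 prove Theorems A and B. The idea is to deform the symbol in small steps and to transfer each step, by a congruence, to an exactly solvable operator. Sections 4–6 prove Theorem C and are independent of Sections 2–3.

## 2. Counting negative eigenvalues on a lattice

### 2.1. Calculus

A *weight* is a function $\mu:\mathbb Z^n\to(0,C]$ with $\mu(x)\le C\langle x-y\rangle^{n+1}\mu(y)$. Put $w=\mu^{1/2}$. A *symbol* is a function $a$ on $\mathbb Z^n\times\mathbb T^n$, $\mathbb T=\mathbb R/2\pi\mathbb Z$, such that
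$$|\partial_\xi^\beta a|\le C_\beta,\qquad|\partial_\xi^\beta(a(x+e_j,\xi)-a(x,\xi))|\le C_\beta\,\mu(x).$$
A real symbol is *regular* if $|a|+|\nabla_\xi a|\ge c$. All constants in this section depend only on $n$ and on bounds of these kinds.

Let $\operatorname{Op}(a)$ be the operator on $\ell^2(\mathbb Z^n)$ with matrix $(2\pi)^{-n}\int e^{i(x-y)\xi}a(x,\xi)\,d\xi$, and let $[a]$ be its self-adjoint part. Write $A\equiv A'$ if $A-A'=wBw$ with $\|B\|\le C$. For self-adjoint operators this implies $A-C\mu\le A'\le A+C\mu$.

By Schur's test, a matrix that is $O(\mu(x)\langle x-y\rangle^{-N})$ for all $N$ is $\equiv0$, and the operators $w^{\pm1}\operatorname{Op}(a)w^{\mp1}$ are bounded. Hence $\equiv$ is preserved under multiplication by $\operatorname{Op}(a)$, and
$$\operatorname{Op}(a)\operatorname{Op}(b)\equiv\operatorname{Op}(ab),\qquad\operatorname{Op}(a)^*\equiv\operatorname{Op}(\bar a).$$

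Until §2.4 everything is $L\mathbb Z^n$-periodic in $x$, and sums over $x$ run over one period. No constant depends on $L$. The Bloch decomposition turns a periodic operator into a field of $L^n\times L^n$ matrices. Let $\tau$ and $\operatorname{ind}$ be the averages, over the Bloch parameter, of the trace and of the number of negative eigenvalues. Thus $\tau(A)=\sum_xA(x,x)$. Put
$$|\mu|=\sum_x\mu(x),\qquad \operatorname{vol}(a)=\sum_x(2\pi)^{-n}|\{\xi:a(x,\xi)<0\}|,\qquad\mathcal D(a)=\operatorname{ind}[a]-\operatorname{vol}(a).$$

### 2.2. A solvable model

Fix an index $i$ and a number $\xi_i^0$. Write $\eta=\xi_i-\xi_i^0$, and let $\xi'$ denote the other variables. Let $\mathsf T$ and $U$ be the Fourier multipliers $\tan(\eta/2)$ and $e^{i\eta}$. The following computation is modelled on Lloyd's [Ll].

**Lemma 2.1.** *Let $K$ be bounded, periodic and self-adjoint, with $K(x,y)=0$ unless $x_i=y_i$. Then almost every fibre of $\mathsf T-K$ is invertible, and*
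$$\operatorname{ind}(\mathsf T-K)=\tau\big(\tfrac12+\tfrac1\pi\arctan K\big).$$

*Proof.* For $|r|<1$ the operator $\mathsf T_r=i(1-rU)(1+rU)^{-1}$ has nonnegative imaginary part. So for $\operatorname{Im}z>0$, the function $\tau((\mathsf T_r-K+z)^{-1})$ is holomorphic in $r$. Conjugation by $e^{i\vartheta x_i}$ preserves $\tau$, fixes $K$ and rotates $r$. The function is therefore constant. Letting $r\to1$ gives
$$\tau((\mathsf T-K+z)^{-1})=\tau((i-K+z)^{-1}).$$
Thus the spectral distribution of $\mathsf T-K$ is that of $-K$ convolved with the Cauchy distribution. ∎

Call a measurable field of matrices *thin* if, for each $\varepsilon>0$, it is the sum of a field of norm $\le\varepsilon$ and a field of mean rank $\le C|\mu|/\varepsilon$. Thinness is preserved by sums and by multiplication by bounded fields. The operator $\mu$ is thin by Chebyshev's inequality.

The field $w(\mathsf T-K)^{-1}w$ is also thin. Indeed, by Sylvester's law and Lemma 2.1, the mean number of eigenvalues of its inverse in $[-s,s)$ is
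$$\operatorname{ind}(\mathsf T-K-s\mu)-\operatorname{ind}(\mathsf T-K+s\mu)=\frac1\pi\int_{-s}^s\tau\big(\mu(1+(K+t\mu)^2)^{-1}\big)dt\le\frac{2s|\mu|}\pi .$$

### 2.3. Stability and deformation

Call a symbol *elementary* if it has one of the forms
$$\pm e,\qquad\pm e\cos^2(\eta/2)\big(\tan(\eta/2)-\kappa(x,\xi')\big),$$
where $e\ge c$ and $\kappa$ are real symbols. Elementary symbols are regular. Below, $C^1$ norms are taken in $\xi$, uniformly in $x$.

**Lemma 2.2.** *Let $a$ be regular. There are $\varepsilon_0\ge c$ and at most $C$ pairs of symbols $0\le b_j,\tilde b_j\le1$, with $\sum b_j=1$ and $\tilde b_j=1$ where $b_j\ne0$, such that the following holds. If $a',\delta$ are real symbols with $\|a'-a\|_{C^1},\|\delta\|_{C^1}\le\varepsilon_0$, there are symbols $m_j$ such that*

- *$m_j=a'$ where $\tilde b_j\neq0$;*
- *$m_j$ and $m_j+b_j\delta$ are elementary;*
- *if $m_j$ has the second form, then $|\eta|\le1$ where $\tilde b_j\ne0$.*

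*Proof.* The functions $a(x,\cdot)$ lie in a compact set $\mathcal K\subset C^\infty(\mathbb T^n)$ determined by the symbol bounds and the regularity constant. Take $(f,\xi^0)\in\mathcal K\times\mathbb T^n$. Near $\xi^0$, $f$ agrees with an elementary symbol $m^0$ independent of $x$. This is clear if $f(\xi^0)\ne0$. Otherwise some $\partial_if(\xi^0)\ne0$; the implicit function theorem and division give $\kappa$ and $e$ locally, and we extend them.

Suppose a real symbol $m$ is sufficiently $C^1$-close to $m^0$ and, in the second case, equals $m^0$ for $|\eta|\ge1$. Then $m$ is elementary. In the second case this is because it has exactly one simple zero besides $\eta=\pi$ on each $\eta$-circle. That zero defines $\kappa$, and division defines $e$. Both depend in a Lipschitz way on $m(x,\cdot)$ in every $C^l$ norm, with a finite loss of derivatives, so both are symbols.

Choose a cutoff $\hat b$ on $\mathcal K\times\mathbb T^n$ equal to 1 near $(f,\xi^0)$. Take it to be the product of a smooth function of $\xi$, supported in a small box where $f=m^0$, and a Lipschitz function supported in a small $C^1$-ball about $f$. If this ball and $\varepsilon_0$ are small enough, then
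$$m=m^0+\hat b(a(x,\cdot),\xi)\,(a'-m^0)$$
is elementary, as are its small perturbations supported in the box.

Finitely many of the open sets $\operatorname{int}\{\hat b=1\}$ cover $\mathcal K\times\mathbb T^n$. Take a subordinate partition of unity and slightly larger cutoffs, Lipschitz in the first variable and smooth in $\xi$. Evaluating them at $(a(x,\cdot),\xi)$ gives $b_j$ and $\tilde b_j$. ∎

**Lemma 2.3.** *If $a$ is regular, then $\operatorname{ind}([a]-s\mu)-\operatorname{ind}([a]+s\mu)\le C_s|\mu|$. Hence every self-adjoint $A\equiv\operatorname{Op}(a)$ has $\operatorname{ind}A=\operatorname{ind}[a]+O(|\mu|)$.*

*Proof.* We must bound the mean number of eigenvalues of $\tilde A=w^{-1}[a]w^{-1}$ in $[-s,s]$. Apply Lemma 2.2 with $a'=a$.

If $m_j$ has the second form, then $(\tan(\eta/2)-\kappa)b_j=f_ja$ for a symbol $f_j$. Put $B_j=\beta(D)\operatorname{Op}(b_j)$, where $\beta$ is smooth, equals 1 for $|\eta|\le1$, and vanishes near $\eta=\pi$. Then $(\mathsf T-[\kappa])B_j=\operatorname{Op}(f_j)[a]+wB_j'w$ with $B_j'$ bounded. Therefore
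$$wB_jw^{-1}=w(\mathsf T-[\kappa])^{-1}w\,\big(w^{-1}\operatorname{Op}(f_j)w\,\tilde A+B_j'\big).$$
If $m_j$ has the first form, then $b_j=f_ja$. The same identity holds with $B_j=\operatorname{Op}(b_j)$ and with $\mu$ as the first factor.

Also $\sum wB_jw^{-1}=I+\mu B'$ with $B'$ bounded. Summing gives $I=R_1\tilde A+R_2$ with $R_1,R_2$ thin. Split $R_l=R_l'+R_l''$ with $\|R_l'\|\le1/(2s+2)$ and with $R_l''$ of mean rank $\le C_s|\mu|$. Then $R_1''\tilde A+R_2''$ is injective on the spectral subspace of $\tilde A$ for $[-s,s]$. ∎

**Proposition 2.4.** *Let $a_t$, $0\le t\le1$, be uniformly regular symbols with $\|a_t-a_{t'}\|_{C^1}\le C|t-t'|$. Then $\mathcal D(a_1)=\mathcal D(a_0)+O(|\mu|)$.*

*Proof. Congruence.* Extend $\mathcal D$ additively to diagonal matrices of regular symbols. Let $a$ and $a'=S^{\mathsf t}aS$ be two such matrices, where the entries of $S$ and $S^{-1}$ are real symbols. The operator $\operatorname{Op}(S)^*[a]\operatorname{Op}(S)\equiv[a']$ has index at most $\operatorname{ind}[a]$. By Lemma 2.3, $\operatorname{ind}[a']\le\operatorname{ind}[a]+C|\mu|$. The reverse inequality follows in the same way, and the volumes are equal. So $\mathcal D(a')=\mathcal D(a)+O(|\mu|)$.

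*Elementary symbols satisfy $\mathcal D(m)=O(|\mu|)$.* By congruence we may take $e=1$, and the first form is then trivial. For the second,
$$\operatorname{Op}(m)\equiv\pm\tfrac14(1+U)^*(\mathsf T-[\kappa])(1+U),$$
and $1+U$ is invertible in almost every fibre. By Lemmas 2.1 and 2.3 it suffices to show that
$$\tau(\arctan[\kappa])=\tau(\operatorname{Op}(\arctan\kappa))+O(|\mu|).$$
For $0\le s\le 1$ we have $(1+s^2[\kappa]^2)\operatorname{Op}(\kappa/(1+s^2\kappa^2))\equiv[\kappa]$. Multiply by $(1+s^2[\kappa]^2)^{-1}$, use $|\tau(RwBw)|\le\|R\|\|B\||\mu|$, and integrate in $s$.

*Deformation.* Cut $[0,1]$ into boundedly many short intervals. On each, add the increment $\delta=\sum b_j\delta$ one term at a time. It remains to compare $a'$ with $a'+b_j\delta$ in the setting of Lemma 2.2. Let $S$ be the $2\times2$ rotation through the angle $\frac\pi2\tilde b_j$, as in the usual excision trick of index theory. Then
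$$S^{\mathsf t}\operatorname{diag}(a',\,m_j+b_j\delta)\,S=\operatorname{diag}(a'+b_j\delta,\,m_j).$$
Indeed, where $b_j\ne0$, $S$ swaps the entries and $m_j=a'$. Where $b_j=0\ne\tilde b_j$, both matrices equal $a'I$. Elsewhere $S=I$ and $b_j=0$. The first two steps now give $\mathcal D(a'+b_j\delta)=\mathcal D(a')+O(|\mu|)$. ∎

### 2.4. Removing periodicity

Lemma 2.3 and Proposition 2.4 also hold when $\mu$ is summable on $\mathbb Z^n$ and the symbols equal 1 outside a finite set of $x$. In this setting ind is the number of negative eigenvalues.

To see this, periodize $\mu$ and $a-1$ with a large period $L$, and identify a period with a cube centred at 0. The symbol bounds are uniform in $L$, and $|\mu|$ and $\operatorname{vol}(a)$ are unchanged. The Bloch fibres of the periodized $[a]-I+s\mu$ converge in norm, uniformly, to the compact operator $[a]-I+s\mu$. So the indices converge for every $s$ outside the countable set where $[a]+s\mu$ has a kernel. Monotonicity in $s$ gives both assertions.

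## 3. Proofs of Theorems A and B

For Theorem A put $p=|\xi|$, $m=1$, $A_0=-\Delta$, $G=\{1\}$ and $\iota=0$. Constants then depend only on $n$.

For Theorem B put $\iota=1$ and $k=\lambda^{1/2m}$. Coercivity gives $a_{2m}\ge c|\xi|^{2m}$ near $\bar\Omega$. Extend $p=a_{2m}^{1/2m}$ to a smooth positive $G$-invariant function on $\mathbb R^n\times(\mathbb R^n\setminus0)$, homogeneous of degree 1 and equal to $|\xi|$ far away. In both cases set
$$W_E(k)=(2\pi)^{-n}|\{(y,\xi):y\in E,\ p(y,\xi)<k\}|.$$

### 3.1. Passing to the lattice

Fix a smooth $\gamma\ge0$ on $[0,\infty)$, supported in some $[0,t_*]$, with $\gamma^2=3$ near 0 and $\gamma^2\ge2-t^{2m}$. Require that $1-\gamma^2$ have the sign of $t-1$, with a simple zero. Fix $r<1/(10\sqrt n)$ so that $p(y,\xi)\le rt_*$ implies $\xi\in(-1,1)^n$.

Put $h=r/k$, dilate space by $1/h$, and write $P(y,\xi)=p(hy,\xi)/r$. Restriction to $\mathbb Z^n$ identifies the functions with Fourier support in $[-\pi,\pi]^n$ with $\ell^2(\mathbb Z^n)$. The operator $\Gamma=\gamma(P)(y,D)$ vanishes on the orthogonal complement of this space. It sends $\delta_x$ to
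$$(2\pi)^{-n}\int e^{i(y-x)\xi}\gamma(P(y,\xi))\,d\xi=O(\langle y-x\rangle^{-N}).$$
Let $n_E(k)$ be the number of eigenvalues of $\Gamma^*1_{E/h}\Gamma$ greater than 1.

A finite set $Z\subset\mathbb Z^n$ and a summable weight $\mu$ are *adapted* to $E$ if
$$\int_{x+[-2,2]^n}|1_{E/h}(y)-1_Z(x)|\,dy+\iota\min(h,1)1_Z(x)\le C\mu(x)\quad\text{for all }x.\tag{3.1}$$
Then $1_Z$ and $1_Z\gamma(P)^2$ are symbols. In the $(x,x')$ matrix entry of $\Gamma^*1_{E/h}\Gamma$, replace $1_{E/h}(y)$ by $1_Z(x)$, and then $P(y,\cdot)$ by $P(x,\cdot)$. Each replacement costs $O(\mu(x)\langle x-x'\rangle^{-N})$. The same replacements apply to the volume. Thus
$$\Gamma^*1_{E/h}\Gamma\equiv\operatorname{Op}(1_Z\gamma(P)^2),\qquad\operatorname{vol}(1-1_Z\gamma(P)^2)=W_E(k)+O(|\mu|).\tag{3.2}$$

We use two adapted pairs. In both, $\mu=\langle\cdot\rangle^{-n-1}*(\mu_0+\iota\min(h,1)1_Z)$.

**(i)** Let $E$ have finite positive measure and finite perimeter. Let $Z$ consist of those $x$ for which $E/h$ fills more than half of $x+[0,1]^n$, and let $\mu_0$ be the integral in (3.1). The Poincaré inequality in $BV$ gives
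$$|\mu|\le Ck^{n-1}(\operatorname{Per}E+\iota|E|).$$

**(ii)** Let $E=\Omega$. Put $Z=\{x:x+[0,1]^n\subset\Omega/h\}$ and $\mu_0(x)=|(\Omega_{1/k}/h)\cap(x+[-2,2]^n)|$. If $x+[-2,2]^n$ is not contained in $\Omega/h$, then its intersection with $\Omega/h$ lies in $\Omega_{1/k}/h$. This gives (3.1), with
$$|\mu|\le C(k^n|\Omega_{1/k}|+\iota k^{n-1}|\Omega|).$$

**Proposition 3.1.** *(a) $|n_E(k)-W_E(k)|\le Ck^{n-1}(\operatorname{Per}E+\iota|E|)$.*

*(b) Let $(Z,\mu)$ be adapted to $E$, with $h\le1$ if $\iota=1$. Let $a$ be a regular symbol that equals 1 for $x\notin Z$ and has the sign of $P-1$ for $x\in Z$. Then every self-adjoint $A\equiv\operatorname{Op}(a)$ has $\operatorname{ind}A=W_E(k)+O(|\mu|)$.*

*Proof.* (a) Use pair (i), and apply Proposition 2.4 to $1-1_Z\gamma(sP)^2$, $1\le s\le2$. By (3.2) and Lemma 2.3, the values of $n_E-W_E$ at $k$ and at $k/2$ differ by at most $Ck^{n-1}(\operatorname{Per}E+\iota|E|)$. Both $n_E(k)\le\operatorname{tr}\Gamma^*1_{E/h}\Gamma$ and $W_E(k)$ are $O(k^n|E|)$, so they tend to 0 with $k$. Sum over $2^{-j}k$. The series converges because $n\ge2$.

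(b) The segment from $a$ to $1-1_Z\gamma(P)^2$ consists of uniformly regular symbols, since both ends are regular and have the same sign. So we may assume $a=1-1_Z\gamma(P)^2$. The pair $(Z,\mu)$ is also adapted to $E'=h(Z+[0,1]^n)$, and $k^{n-1}(\operatorname{Per}E'+\iota|E'|)\le C|\mu|$. Apply (a) to $E'$, then (3.2) and Lemma 2.3. ∎

### 3.2. Comparison of forms

Choose a smooth $F\ge t^{2m}$ on $[0,\infty)$ that is constant near 0, less than 1 on $[0,1)$, and equal to $t^{2m}$ for $t\ge1/2$. For $u\in C_c^\infty(\Omega)$, transported unitarily to the dilated coordinates, we have
$$(2-C\iota h)\|u\|^2-\|\Gamma^*u\|^2\le k^{-2m}(A_0u,u)\le(Bu,u),\tag{3.3}$$
where $B=\operatorname{Re}F(P)(y,D)+C\iota h\langle D\rangle^{2m}$.

For $\iota=0$ this is Plancherel's theorem. For $\iota=1$ and large $k$, extend $A_0$ from a neighbourhood of $\bar\Omega$ to a self-adjoint classical operator $\tilde A$ with positive principal symbol on a large torus. Then $\mathsf P=\max(\tilde A,1)^{1/2m}$ is elliptic and classical of order 1, and the spectral theorem gives
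$$2-\gamma^2(\mathsf P/k)\le k^{-2m}\tilde A\le F(\mathsf P/k).$$
We use Strichartz's functional calculus [Ta, Ch. XII, §1]: if $f$ ranges over a bounded subset of $S^l(\mathbb R)$, then $f(\mathsf P)$ has symbol $f(\sigma_1(\mathsf P))$ modulo a bounded set of operators of order $l-1$. Apply it to $k(\gamma^2(t/k)-3)$ with $l=1$, and to $k^l(F(t/k)-F(0))$ with $l=\max(1,2m)$. Since $\Gamma\Gamma^*=\gamma^2(P)(y,D)+O(h)$, this proves (3.3).

**Upper bounds.** By (3.3), the total number of eigenvalues below $k^{2m}$ is at most
$$\operatorname{ind}\big(I-(1+C\iota h)\Gamma^*1_{\Omega/h}\Gamma\big).$$
Proposition 3.1(a) gives the perimeter bound of Theorem A. Proposition 3.1(b) with pair (ii) gives the upper bound $W_\Omega(k)+C|\mu|$ in both theorems.

**Lower bounds.** Let $\Omega'$ be the intersection of $\Omega$ with an open polyhedral fundamental cone of $G$. For Theorem A, $\Omega'=\Omega$. For Theorem B, $|\Omega'_\varepsilon|=O(\varepsilon)$. Use pair (ii) for $\Omega'$.

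Choose $0\le\psi\le1$ in $C_c^\infty$, with uniformly bounded derivatives, equal to 1 on $(\Omega'\setminus\Omega'_{1/k})/h$ and supported in $(\Omega'\setminus\Omega'_{1/(2k)})/h$. Choose $0\le\phi\le1$ in $C_c^\infty((-2,2)^n)$, equal to 1 on $[-1,1]^n$. Then $J=\psi\phi(D)$ is a contraction from $\ell^2(\mathbb Z^n)$ to $L^2$. Put $A=I+J^*(B-2)J$. Then
$$A\ge J^*(B-1)J,\qquad A\equiv\operatorname{Op}\big(1+1_Z\phi^2(F(P)-2)\big).$$
The second relation is proved like (3.2). The operator $B$ maps Schwartz bumps at $x$ to Schwartz bumps at $x$, uniformly, so each factor $\psi$ can be replaced in turn by $1_Z(x)$.

Let $T_g$ denote the action of $g\ne1$, and put $S=\operatorname{supp}\psi$. The entry $(BT_gJ\delta_{x'},J\delta_x)$ decays rapidly in
$$R=1+|x-gx'|+\operatorname{dist}(x,S)+\operatorname{dist}(x',S).$$
Unit cubes meeting $S$ belong to $Z$, and unit cubes meeting $gS$ do not. So within distance $CR$ of $x$ there is a jump of $1_Z$, and there $\mu\ge c$. The same holds for $x'$. The entry is therefore $O(w(x)w(x')\langle x-gx'\rangle^{-N})$.

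By Schur's test and (3.3), the form $k^{-2m}A_0-1$, evaluated at $\sum_gT_gJv_g$, is at most $\sum_g((A+C\mu)v_g,v_g)$. Hence it is negative on a $G$-module consisting of $\operatorname{ind}(A+C\mu)$ copies of the regular representation. By Proposition 3.1(b),
$$\operatorname{ind}(A+C\mu)=W_\Omega(k)/|G|+O(|\mu|).$$

This completes the proof of Theorem A and gives the lower bound for each $N_\chi$. Since $\sum d_\chi^2=|G|$, the upper bound for $\sum_\chi N_\chi$ then gives the upper bound for each $N_\chi$. Theorem B follows. ∎

## 4. Lipschitz domains: the region near the boundary

From now on $\Omega$ is bounded and Lipschitz, $k\ge1$, and the notation of Sections 2–3 is released. Let $H$ be the Dirichlet or Neumann Laplacian. We work with
$$\mathsf H=H+\alpha V,\qquad V=k^2e^{-kd},\qquad|\alpha|\le1 .$$
The parameter $\alpha$ will be used in Section 5 to avoid concentration at the boundary.

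Let $e_\kappa(x)$ be the diagonal of the kernel of $1_{\mathsf H<\kappa^2}$, where $k/2\le\kappa\le2k$. The Gaussian bound for $H$ [D, §3.2] and Trotter's formula give
$$0\le e^{-\mathsf H/k^2}(x,y)\le Ck^ne^{-ck^2|x-y|^2},\qquad e_\kappa(x)\le Ck^n.\tag{4.1}$$

We also use Beurling's functions [V]. They are entire functions with $B_-\le1_{(-\infty,0)}\le1_{(-\infty,0]}\le B_+$ on $\mathbb R$. The derivatives $B_\pm'$ are integrable, with Fourier support in $[-1,1]$. The errors $|B_\pm-1_{(-\infty,0)}|$ are $O(\langle s\rangle^{-2})$ and have integral $\pi$.

The first lemma needs free propagation in only one time direction, an idea going back to Seeley and Ivrii.

**Lemma 4.1.** *Let $\varepsilon\ge1/k$ and $S=(k\varepsilon)^{1/3}$. Let $\phi\in C_c^\infty(B(x_0,\varepsilon))$ be real, with $|\nabla^j\phi|\le C\varepsilon^{-j}$ for $j\le2$. Let $\ell:S^{n-1}\to[\varepsilon,\varepsilon S]$ be measurable. Suppose that for each $\theta$, one of the segments $x_0\pm[0,\ell(\theta)]\theta$ lies in $\{x\in\Omega:d\ge2\varepsilon\}$. Then*
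$$\Big|\int\phi^2(e_\kappa-c_n\kappa^n)\Big|\le Ck^{n-1}\varepsilon^n\int_{S^{n-1}}\frac{d\theta}{\ell(\theta)} .$$

*Proof.* By (4.1) we may assume that $S$ is large. Errors of size $k^{n-1}\varepsilon^{n-1}/S$ are acceptable. Put $u_\xi=\phi e^{ix\xi}$ and $\Pi=1_{\mathsf H<\kappa^2}$. A subscript 0 refers to $-\Delta$ on $\mathbb R^n$. We must estimate
$$(2\pi)^{-n}\int(\|\Pi u_\xi\|^2-\|\Pi_0u_\xi\|^2)\,d\xi .$$
Note that $V\le C\varepsilon^{-2}$ where $d\ge\varepsilon$, and that
$$(\mathsf H-|\xi|^2)u_\xi=(-2i\xi\cdot\nabla\phi-\Delta\phi+\alpha V\phi)e^{ix\xi}.\tag{4.2}$$

*Away from the energy shell.* For $|\xi|>2\kappa$ we have $\|\Pi u_\xi\|\le C|\xi|^{-2}\|\Pi(\mathsf H-|\xi|^2)u_\xi\|$. By (4.1), $\int\|\Pi(fe^{ix\xi})\|^2d\xi\le Ck^n\|f\|^2$ for every $f$. So this region contributes at most $Ck^{n-2}\varepsilon^{n-2}$.

For $|\xi|\le2\kappa$, (4.2) and Chebyshev's inequality give
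$$\big|\|\Pi u_\xi\|^2-1_{|\xi|<\kappa}\|\phi\|^2\big|\le C\varepsilon^{n-2}\big||\xi|-\kappa\big|^{-2}.$$
Both estimates also hold for $\Pi_0$. So the region $||\xi|-\kappa|>S/\varepsilon$ is acceptable.

*On the shell.* Let $\xi=s\theta$ with $|s-\kappa|\le S/\varepsilon$, and put $\mathsf L=(\mathsf H-s^2)/2s$. While it stays in $\{d\ge\varepsilon\}$, the packet $\phi(x-t\theta)e^{ix\xi}$ solves $i\partial_tu=\mathsf Lu$ with an $L^2$ error $O(\varepsilon^{n/2}/(k\varepsilon^2))$. The same holds for $\mathsf L_0$. By Duhamel's formula,
$$|(e^{-it\mathsf L}u_\xi,u_\xi)-(e^{-it\mathsf L_0}u_\xi,u_\xi)|\le C\varepsilon^n|t|/(k\varepsilon^2)$$
for $|t|\le\ell$ and one sign of $t$. Complex conjugation gives the other sign.

It follows that the expectations in $u_\xi$ of $B_\pm(\ell(\mathsf H-\kappa^2)/4\kappa)$ and of its free counterpart differ by at most $C\varepsilon^n\ell/(k\varepsilon^2)\le C\varepsilon^nS^{-2}$. This is acceptable, since the shell has volume $O(k^{n-1}S/\varepsilon)$.

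Finally, replacing $B_\pm$ by $1_{(-\infty,0)}$ for the free operator costs, for each $\theta$, at most
$$Ck^{n-1}\int|\hat\phi(\eta)|^2\int_{|s-\kappa|\le S/\varepsilon}\big\langle\ell(|s\theta+\eta|^2-\kappa^2)/4\kappa\big\rangle^{-2}ds\,d\eta .$$
For $|\eta|\le\kappa/4$ the inner integral is $O(1/\ell)$. The remaining $\eta$ carry mass $O(\varepsilon^nS^{-6})$, which is acceptable. ∎

Let $\omega_r$ be the mollification of $\frac\pi21_{\Omega\setminus\Omega_{2r}}$ by a fixed radial mollifier of radius $r$. It equals 0 for $d\le r$ and $\pi/2$ for $d\ge3r$. For large $M$ and small $\delta$ put
$$\psi_{\rm bd}=\cos\omega_{M/k},\qquad\psi_{\rm mid}=\sin\omega_{M/k}\cos\omega_\delta,\qquad\psi_{\rm int}=\sin\omega_\delta .$$
For large $k$ their squares sum to 1.

**Lemma 4.2.** *Uniformly in $\alpha$, $\kappa$ and large $k$,*
$$\Big|\int\psi_{\rm mid}^2(e_\kappa-c_n\kappa^n)\Big|\le\mathcal E(M,\delta)\,k^{n-1},$$
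*where $\mathcal E(M,\delta)\to0$ as $M\to\infty$ and $\delta\to0$.*

*Proof. Short chords.* Let $E=\{x_n>f(x')\}$, with $f$ smooth and Lipschitz and $\nabla f\in L^2$. Let $\mathsf c(x,\theta)$ be the length of the chord of $E$ through $x$ in direction $\theta$. We claim that
$$\int_E\int_{S^{n-1}}\frac{1_{\mathsf c<R}}{\mathsf c}\,d\theta\,dx\le C\int\min(1,R|\eta|)^2|\widehat{\nabla f}(\eta)|^2d\eta .\tag{4.3}$$
The left side is the integral, over all lines, of the number of chords shorter than $R$. Cover $\mathbb R^{n-1}$ by boundedly overlapping cubes $\mathsf Q$ of side $4R$, so that each such chord lies over one of them. Put $\mathsf n=(-\nabla f,1)$, and let $\bar{\mathsf n}$ be its mean on $\mathsf Q$.

A chord has an entry point and an exit point, so $(\theta\cdot\mathsf n)(\theta\cdot\bar{\mathsf n})\le0$ at one of them. At that point $|\theta\cdot\mathsf n|\le|\mathsf n-\bar{\mathsf n}|$. By the area formula, the left side of (4.3) is at most
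$$\sum_{\mathsf Q}\int_{\mathsf Q}\int_{|\theta\cdot\mathsf n|\le|\mathsf n-\bar{\mathsf n}|}|\theta\cdot\mathsf n|\,d\theta\,dx'\le C\sum_{\mathsf Q}\int_{\mathsf Q}|\mathsf n-\bar{\mathsf n}|^2\le CR^{1-n}\int_{|z|\le CR}\|\nabla f(\cdot+z)-\nabla f\|_2^2\,dz .$$
Plancherel's theorem gives (4.3).

*Summing over scales.* Insert a partition of unity $\sum\chi^2=1$, and work in a chart where $\Omega=\{x_n>g(x')\}$, with $g$ Lipschitz and compactly supported. Put
$$r_j=k^{-1}M^{(9/8)^j},\qquad R_j=\min(r_{j+2},\sqrt\delta),\qquad\psi_j=\sin\omega_{r_j}\cos\omega_{r_{j+1}}\cos\omega_\delta .$$
Then $\psi_{\rm mid}^2=\sum_{j\ge0}\psi_j^2$, and only indices with $r_j\le3\delta$ occur.

Let $g_j$ be a smooth Fourier truncation of $g$ to $|\eta|\le C/r_j$ with $|g_j-g|\le r_j/8$. Put $E_j=\{x_n>g_j+r_j/4\}$ and $\varepsilon_j=cr_j$. For small $c$ we have, within the chart,
$$\{x\in\Omega:d>r_j/2\}\subset E_j\subset\{x\in\Omega:d\ge2\varepsilon_j\}.$$

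Fix $\varphi\in C_c^\infty(B(0,1))$ with $\int\varphi^2=1$. Apply Lemma 4.1 to $\chi\psi_j\varphi((\cdot-x_0)/\varepsilon_j)$, with $\ell=\min(\mathsf c/2,R_j)$ and chords taken in $E_j$. This is allowed for large $M$ because $(9/8)^2<4/3$. Integrate against $\varepsilon_j^{-n}dx_0$ and use (4.3). The $j$-th contribution is at most $Ck^{n-1}$ times
$$\frac{\min(r_{j+1},\delta)}{R_j}+\int_{|\eta|\le C/r_j}\min(1,R_j|\eta|)^2|\widehat{\nabla g}|^2d\eta .$$

The first terms sum to $O(M^{-1/8}+\sqrt\delta)$. For the second terms, fix $\eta$ and let $j^*$ be the last index that contributes. For $j\le j^*-2$ we have $R_j\le2^{j+2-j^*}\min(C/|\eta|,3\delta)$. So the second terms sum to at most $C\int\min(1,\delta|\eta|^2)|\widehat{\nabla g}|^2d\eta$. This tends to 0 with $\delta$. ∎

Use (4.1) for $\psi_{\rm bd}$, Lemma 4.2 for $\psi_{\rm mid}$, and Lemma 4.1 with fixed $\varepsilon=\ell$ for $\psi_{\rm int}$. This gives, uniformly in $\alpha$ and $\kappa$,
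$$\operatorname{tr}1_{\mathsf H<\kappa^2}=c_n|\Omega|\kappa^n+O(k^{n-1}).\tag{4.4}$$

**Blow-ups.** Let $y\in\partial\Omega$ be a point of differentiability. The uniformly Lipschitz domains $k(\Omega-y)$ converge locally to a half-space $\mathbb H$. Weak solutions that are locally bounded in $H^1$ have subsequences converging to weak solutions on $\mathbb H$ with the same boundary condition. In the Dirichlet case this is seen by extending by zero. In the Neumann case one passes to the limit against test functions in $C_c^\infty(\mathbb R^n)$.

Let $e^\alpha(t)$ be the diagonal of the spectral projection onto $(-\infty,1)$ of $-\Delta+\alpha e^{-d}$ on $\mathbb H$, at distance $t$ from the boundary. The blow-up of $\psi_{\rm bd}^2$ is $\Theta(t/M)$ for a fixed smooth cutoff $\Theta$. Put
$$b_M(\alpha)=\int_0^\infty\Theta(t/M)(e^\alpha(t)-c_n)\,dt .$$

**Lemma 4.3.** *If $\alpha=\alpha_k\to\alpha_*$, then $k^{1-n}\int\psi_{\rm bd}^2(e_k-c_nk^n)\to|\partial\Omega|\,b_M(\alpha_*)$. The function $b_M$ is continuous, and $b_M(0)\to\mp c_{n-1}/4$ as $M\to\infty$.*

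*Proof.* Blow up at $y$. By the preceding remark, the resolvents, extended by zero to $L^2(\mathbb R^n)$, converge weakly at nonreal points. By the resolvent identity they converge strongly. The limit operator has no eigenvalues, as one sees by Fourier transformation along $\partial\mathbb H$. So the spectral projections onto $(-\infty,1)$ converge strongly.

Their kernels are bounded by (4.1), and locally equicontinuous by interior regularity. Hence the kernels converge locally uniformly. In a chart, write $x=(y',g(y')+t/k)$ and apply dominated convergence to get the first claim. The same argument on $\mathbb H$ gives the continuity of $b_M$. The last claim follows from
$$e^0(t)=c_n\mp(2\pi)^{-n}\int_{|\xi|<1}\cos(2t\xi_n)\,d\xi .\qquad∎$$

## 5. The law of reflection

Put $\Lambda=(\mathsf H-k^2)/2k$ and $\Pi_T=1_{|\Lambda|\le T}$. By (4.4), $\operatorname{tr}\Pi_T\le C_Tk^{n-1}$.

### 5.1. Choice of $\alpha$

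We use spectral averaging, as in Wegner's estimate. Let $F$ decrease smoothly from 1 to 0 on $[-2T,2T]$, with $F'<0$ on $[-T,T]$. Then
$$\partial_\alpha\operatorname{tr}F(\Lambda)=(2k)^{-1}\operatorname{tr}(VF'(\Lambda)),$$
so (4.4) gives $\int_{-1}^1\operatorname{tr}(V\Pi_T)\,d\alpha\le C_Tk^n$. Sum over integers $T$ with weights $2^{-T}/C_T$. It follows that in any fixed subinterval of $[-1,1]$ we can choose $\alpha_k$ with
$$\operatorname{tr}(V\Pi_T)\le C'_Tk^n\quad\text{for all }T.\tag{5.1}$$
From now on $\alpha=\alpha_k\to\alpha_*$ satisfies (5.1), and we pass to subsequences freely.

### 5.2. Semiclassical measures

For $Z:L^2(\mathbb R^n)\to L^2(\Omega)$ put $\|Z\|_*^2=k^{1-n}\|Z\|_{HS}^2$. Using an orthonormal basis $(\epsilon_j)$, identify $Z$ with the function $k^{(1-n)/2}(Z\epsilon_j)_j\in L^2(\Omega;\ell^2)$.

Bounded sequences $u,v$ in this space have, along a subsequence, semiclassical measures $f_u,f_v$ and a joint measure $f_{u,v}$, with parameter $1/k$ [Z, Ch. 5]. They satisfy $|f_{u,v}|(E)^2\le f_u(E)f_v(E)$. In particular, $f_u$ depends continuously on $u$ in total variation. If $\Lambda u$ is bounded, then $f_u$ is carried by $S\Omega$ and locally no mass escapes to $|\xi|=\infty$.

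Fix $\beta\in C_c^\infty(\frac12,2)$ equal to 1 near 1. For real $a\in C_c^\infty(S\Omega)$, let $A_a$ be the semiclassical left quantization of $a(x,\xi/|\xi|)\beta(|\xi|)$. Suppose $d\ge4t_0$ on $\operatorname{supp}a$. Nonstationary phase and Duhamel's formula give
$$e^{-it\Lambda}A_a=e^{-it\Lambda_0}A_a+O_{HS}(|t|k^{-\infty}),\qquad|t|\le t_0,\tag{5.2}$$
where $\Lambda_0$ is the free operator.

Let $\rho(s)=\int\varsigma(t)e^{-its}dt$ with $\varsigma\in C_c^\infty(-t_0,t_0)$. Computing with $\Lambda_0$, and substituting $s=k(|\xi|^2-1)/2$ in the trace, gives two facts.

**(F1)** The quantity $k^{1-n}\operatorname{tr}(A_a^*\rho(\Lambda-s)A_a)$ is bounded uniformly in $k$ and $s$. For fixed $s$ it tends to $(2\pi)^{-n}\int a^2\int\rho$.

**(F2)** The semiclassical measure of $Z=\rho(\Lambda)A_a$ has density
$$f_Z=(2\pi)^{1-n}\int|\varsigma(t)|^2\,a^2\circ\Phi_{-t}\,dt,$$
and no mass is lost: $\|Z\|_*^2\to\int f_Z$.

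**Proposition 5.1.** *For every $t\in\mathbb R$, the semiclassical measure of $e^{-it\Lambda}Z$ has density $f_Z\circ\Phi_{-t}$.*

*Proof.* **Step 1: discarding a small subspace.** Fix $T$ and $\varepsilon>0$. By (5.1) and Chebyshev's inequality there is a projection $Q\le\Pi_T$ with
$$\operatorname{tr}(\Pi_T-Q)\le\varepsilon k^{n-1},\qquad QVQ\le(C_T'/\varepsilon)\,k .$$
Put $u(t)=Qe^{-it\Lambda}Z$ and $v(t)=[Q,\Lambda]e^{-it\Lambda}Z$. Since $Z$ is bounded in operator norm,
$$i\partial_tu=\Lambda u+v,\qquad\|v\|_*\le CT\sqrt\varepsilon,\qquad\|u-e^{-it\Lambda}Z\|_*\le C\sqrt\varepsilon+\|(1-\Pi_T)Z\|_*.\tag{5.3}$$
By (F1), the last term tends to 0 as $T\to\infty$, uniformly in $k$.

Both $u$ and $v$ are uniformly Lipschitz in $t$. So one subsequence defines $f_t=f_{u(t)}$ and $h_t=2\operatorname{Im}f_{v(t),u(t)}$ for all $t$. The total variation of $h_t$ is at most $CT\sqrt\varepsilon$. In Steps 2 and 3 constants may depend on $T$ and $\varepsilon$.

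**Step 2: non-concentration.** Let $w\in\operatorname{ran}Q$ with $\|w\|=1$. Testing the equation for $w$ against $e^{-kd}w$ gives
$$\int e^{-kd}(|\nabla w|^2+k^2|w|^2)\le Ck .$$
Put $\zeta=\sin\omega_{2/k}$, $U=\zeta w$ and $\mathsf F=(\Delta+k^2)U$. Then
$$|\mathsf F|\le2k|\Lambda w|+Ce^{-kd}(k^2|w|+k|\nabla w|),$$
and hence $\int|\mathsf F|(|\nabla U|+k|U|)\le Ck^2$.

We use Morawetz's multiplier, as in [PV]. Let $R=(s^2+|x-x_0|^2)^{1/2}$ with $s\ge1/k$, and $\phi=s^2R^{-3}$. Integration by parts gives
$$\int\nabla^2R(\nabla U,\nabla\bar U)=\tfrac14\int\Delta^2R\,|U|^2-\operatorname{Re}\int\mathsf F\big(\nabla R\cdot\nabla\bar U+\tfrac12\Delta R\,\bar U\big),$$
$$k^2\int\phi|U|^2=\int\phi|\nabla U|^2-\tfrac12\int\Delta\phi\,|U|^2+\operatorname{Re}\int\mathsf F\phi\bar U .$$
We have $\nabla^2R\ge\phi I$ and $|\Delta^2R|+|\Delta\phi|\le C_ns^{-2}\phi$. Therefore $(k^2-C_ns^{-2})\int\phi|U|^2\le Ck^2$. Take $ks$ larger than a dimensional constant, and use $\|w-U\|^2\le C/k$. After enlarging $C$ we obtain
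$$\int_{B(x_0,s)\cap\Omega}|w|^2\le Cs\qquad(s\ge1/k).\tag{5.4}$$

Write $w=e^{-2\Lambda/k}(w+w')$, where $\|w'\|\le C/k$. Then (4.1) and (5.4) give $\|w\|_\infty\le Ck^{(n-1)/2}$. Also $\|\Lambda w\|_\infty\le Ck^{n/2}$ by (4.1). For the $\ell^2$-valued function $u$, these bounds and the interior gradient estimate give
$$|u|\le C,\qquad|(\mathsf H-k^2)u|\le Ck^{3/2},\qquad|\nabla u|\le Ck\ \text{ where }d\ge1/k.\tag{5.5}$$

Next we show that $f_t$ has a density bounded by $C$. Let $b\in C_c^\infty(S\Omega)$ be real and supported over $B(x_0,s)$, with $s\le d(x_0)/10$ and $sT\le1/2$. Choose a probability density $\varsigma_1\in C_c^\infty(-s,s)$ with $\|\varsigma_1\|_2^2\le C/s$. Its transform $\rho_1$ satisfies $|\rho_1-1|\le sT$ on $[-T,T]$.

By (F2), $Y=\rho_1(\Lambda)A_b$ concentrates in $B(x_0,3s)$, and $\lim\|Y\|_*^2\le C\|b\|_2^2/s$. Since
$$QA_b=QY+Q(\rho_1(\Lambda)^{-1}-1)\Pi_TY,$$
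(5.4) gives $\limsup\|QA_b\|_*\le C\|b\|_2$. Hence $\int b^2\,df_t=\lim\|A_b^*u(t)\|_*^2\le C\|b\|_2^2$, as claimed. It follows that $h_t$ is absolutely continuous too.

**Step 3: the flux through the boundary.** Fix $X\in\mathbb R^n$ with $|X|\le1$, and let the superscript $X$ denote translation by $X/k$. With brackets denoting the $\ell^2$ product, put
$$\varrho=\langle u,u^X\rangle,\qquad J=\frac{\langle\nabla u,u^X\rangle-\langle u,\nabla u^X\rangle}{2ik},\qquad\mathcal S=-i\langle v,u^X\rangle+i\langle u,v^X\rangle .$$
For $\varphi\in C_c^\infty(\mathbb R\times\mathbb R^n)$, equation (5.3) gives
$$\iint\zeta\,(\varrho\,\partial_t\varphi+J\cdot\nabla\varphi+\mathcal S\varphi)=\iint\varphi\,\sigma_k,\qquad\sigma_k=-J\cdot\nabla\zeta+\frac{i\alpha}{2k}\zeta(V-V^X)\varrho .\tag{5.6}$$
By (5.5), $|\sigma_k|\le Cke^{-kd}$. On $\operatorname{supp}\zeta$, the functions $\varrho$ and $J$ are bounded and $\mathcal S$ is bounded in $L^2$. So the left side of (5.6) tends to
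$$\int_{\mathbb R}\int_{S\Omega}e^{iX\cdot\theta}\big(f_t\,(\partial_t+\theta\cdot\nabla)\varphi+h_t\varphi\big).\tag{5.7}$$
We claim that
$$\limsup_k\Big|\iint\varphi\sigma_k\Big|\le C\int_{\mathbb R}\int_{\partial\Omega}|\varphi|\,|X\cdot\nu|\,dS\,dt .\tag{5.8}$$

Work in a chart. Fix $N\ge1$ and $\eta\in C_c^\infty(\mathbb R^{n-1})$ of integral 1. For $y=(y',g(y'))$ put
$$\Sigma_k(t,y)=(k/N)^{n-1}\int\eta(k(x'-y')/N)\,\sigma_k(t,x)\,dx .$$
This is bounded, and $\iint\varphi\sigma_k=\iint\varphi(t,y)\Sigma_k\,dy'dt+o(1)$.

Fix $t$ and a point of differentiability $y$. By (5.5), Caccioppoli's inequality and interior estimates, the kernels $\langle u(t,y+x/k),u(t,y+z/k)\rangle$ have subsequences converging in $C^1_{\rm loc}(\mathbb H\times\mathbb H)$. Any limit $K(x,z)$ is bounded by $C$. It solves $(\Delta+1-\alpha_*e^{-d})K=0$, with the boundary condition, in each variable. By odd or even reflection, $\nabla_xK$, $\nabla_zK$ and $\nabla_x\nabla_zK$ are continuous and bounded by $C$ up to the boundary.

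The corresponding limit of $\Sigma_k$ is $N^{1-n}\int\eta(x'/N)\sigma\,dx$. Here $\sigma$ is formed as in (5.6), with $k=1$, from
$$\varrho=K(x,x-X),\qquad J=\tfrac1{2i}(\nabla_x-\nabla_z)K(x,x-X).$$
Replacing $X$ by its tangential part changes $\sigma$ by $O(|X\cdot\nu(y)|e^{-d})$.

For tangential $X$ the potential term vanishes, and $\operatorname{div}J=0$. Under either boundary condition, $J\cdot\nu=0$ on $\partial\mathbb H$. Hence
$$\int\eta(x'/N)\,\sigma=-\int(1-\zeta)\,J\cdot\nabla[\eta(x'/N)]=O(N^{n-2}).$$
Thus $\limsup_k|\Sigma_k(t,y)|\le C(|X\cdot\nu(y)|+1/N)$. Fatou's lemma and $N\to\infty$ give (5.8).

**Step 4: transport.** The functions $e^{iX\cdot\theta}$, $|X|\le1$, span a dense subspace of $C(S^{n-1})$. Taking $\varphi$ supported in $\mathbb R\times\Omega$ in (5.7) and (5.8) therefore gives
$$(\partial_t+\theta\cdot\nabla)f=h .$$
So $f$ is absolutely continuous along almost every chord, and has bounded endpoint values $f^\partial$.

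Integrating along chords and using the area formula turns (5.7) into a boundary integral. Then (5.8) gives, for almost every $(t,y)$,
$$\Big|\int_{S^{n-1}}e^{iX\cdot\theta}(\theta\cdot\nu)f^\partial(t,y,\theta)\,d\theta\Big|\le C|X\cdot\nu(y)| .$$
This holds first for a countable dense set of $X$, and then by continuity for all $|X|\le1$.

Take $X\perp\nu(y)$. The integral is then the Fourier transform, in the tangential component of $\theta$, of the difference between the values of $f^\partial$ at two mirror-image directions. It is entire and vanishes near 0. So $f^\partial$ obeys the law of specular reflection.

Following billiard orbits, we get $\|f_t\circ\Phi_t-f_0\|_{L^1}\le CT\sqrt\varepsilon\,|t|$, with $C$ independent of $T$ and $\varepsilon$. Let $\varepsilon\to0$ and then $T\to\infty$, using (5.3). ∎

## 6. Periodic orbits and the proof of Theorem C

Let $L(z)\le\infty$ be the least period of $z\in S\Omega$ under $\Phi_t$. Integrating along chords and using the invariance of the billiard measure gives
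$$\pi(2\pi)^{-n}\int_{S\Omega}\frac{dz}{L(z)}=\tfrac12c_{n-1}|\partial\Omega|\,\varpi(\Omega).\tag{6.1}$$

Along a subsequence there is a positive measure $m$ on $S\Omega\times\mathbb R$ such that
$$k^{1-n}\operatorname{tr}(A_a^*\phi(\Lambda)A_a)\to\int a(z)^2\phi(s)\,dm$$
for $\phi\in C_c(\mathbb R)$. Indeed, for $\phi\ge0$ the limit is given by the semiclassical measure of $\phi(\Lambda)^{1/2}$, and it is additive in $\phi$. By (F1), the convergence extends to rapidly decreasing continuous $\phi$.

For a bounded Borel function $b\ge0$ of compact support, let $m_b$ be the $s$-marginal of $b\,m$. By (F1), $m_b([s,s+1])\le C\|b\|_1$, where $C$ depends only on the distance from $\operatorname{supp}b$ to the boundary.

**Lemma 6.1.** *If $L>L_0$ wherever $b\ne0$, then the Fourier transform of $m_b-(2\pi)^{-n}\|b\|_1\,ds$ vanishes on $(-L_0,L_0)$.*

*Proof.* Take $t_0$ small and $\rho$ as in §5.2, and put $I_b(t)=\int e^{-its}|\rho(s)|^2dm_b$. Let $3t_0\le|t|<L_0-2t_0$.

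For smooth $a$ and $Z=\rho(\Lambda)A_a$, we have $I_{a^2}(t)=\lim(e^{-it\Lambda}Z,Z)_*$. By (F2), Proposition 5.1 and Cauchy–Schwarz,
$$|I_{a^2}(t)|^2\le\int f_Z\cdot\int f_Z(z)\,1[\Phi_tz\in\operatorname{supp}f_Z]\,dz .$$
Write $a^2=\sum a_i^2$ with supports of diameter at most $\varepsilon$. Both $I_{a^2}$ and $f_Z$ are additive in $a^2$. Apply the inequality to each $a_i$ and use Cauchy–Schwarz in $i$:
$$|I_{a^2}(t)|^2\le\int f_Z\cdot\int f_Z(z)\,1\big[\operatorname{dist}(\Phi_tz,\Phi_{[-2t_0,2t_0]}z)\le C\varepsilon\big]\,dz .$$
As $\varepsilon\to0$ the last set shrinks to a subset of $\{L\le L_0\}$. Since $L$ is invariant under the flow,
$$|I_{a^2}(t)|\le C_\rho\|a\|_2\,\|a1_{L\le L_0}\|_2 .$$
Letting $a\to\sqrt b$ in $L^2$ gives $I_b(t)=0$. The corresponding integral against $ds$ also vanishes for these $t$.

For $|t|\le3t_0$ and small $t_0$, (F1) gives $I_b(t)=(2\pi)^{-n}\|b\|_1\int e^{-its}|\rho|^2ds$. So this identity holds for all $|t|<L_0-2t_0$. Now let $\varsigma$ run through an approximate identity. ∎

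**Lemma 6.2.** *We have*
$$\limsup_k\,k^{1-n}\Big|\int\psi_{\rm int}^2(e_k-c_nk^n)\Big|\le\pi(2\pi)^{-n}\int_{S\Omega}\frac{dz}{L(z)}.$$

*Proof.* Put $\psi=\psi_{\rm int}$ and $A=A_\psi$. The off-shell estimates in Lemma 4.1 give
$$\int\psi^2(e_k-c_nk^n)=\operatorname{tr}A^*(1_{\Lambda<0}-1_{\Lambda_0<0})A+O(k^{n-2}).$$
Let $F(s)=\int_s^\infty\rho$, where $\rho$ is real and even, has integral 1, and has small Fourier support. By (5.2), $\operatorname{tr}A^*(F(\Lambda)-F(\Lambda_0))A=O(k^{-\infty})$.

The function $r=1_{(-\infty,0)}-F$ is rapidly decreasing and odd away from 0, so $\operatorname{tr}A^*r(\Lambda_0)A=o(k^{n-1})$. It remains to bound $k^{1-n}\operatorname{tr}A^*r(\Lambda)A$. Its upper limit is at most
$$\int(1_{s\le0}-F(s))\,dm_{\psi^2}.$$

Split $\psi^2$ into finitely many pieces $b$, on each of which $1/L$ is nearly constant. For each piece take $L_1<\inf_{b\neq0}L$. Since $L\ge2\delta$ on $\operatorname{supp}\psi$, we may assume that the Fourier support of $\rho$ lies in $[-L_1,L_1]$.

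The function $B_+(L_1s)-F(s)$ majorizes $1_{s\le0}-F$. It is $O(\langle s\rangle^{-2})$, has Fourier support in $[-L_1,L_1]$, and has integral $\pi/L_1$. Since $m_b$ is translation bounded, Lemma 6.1 shows that its integral against $m_b$ is $\pi(2\pi)^{-n}\|b\|_1/L_1$. Summing over the pieces and refining gives the upper bound. The lower bound follows in the same way from $B_-$. ∎

*Proof of Theorem C.* Let $\varepsilon>0$. Choose $M$ and $\delta$ so that
$$\mathcal E(M,\delta)<\varepsilon,\qquad|b_M(0)\pm c_{n-1}/4|<\varepsilon .$$
Then choose $\alpha_0>0$ so that $|b_M(\alpha)-b_M(0)|<\varepsilon$ for $|\alpha|\le\alpha_0$.

Given any sequence $k\to\infty$, choose $\alpha_k\in[-\alpha_0,0]$ satisfying (5.1). Then $N_{D/N}(k)\le\int_\Omega e_k$. Lemmas 4.2, 4.3 and 6.2, together with (6.1), give along a subsequence
$$\limsup k^{1-n}\big(N_{D/N}(k)-c_n|\Omega|k^n\big)\le\big(\mp\tfrac14+\tfrac12\varpi\big)c_{n-1}|\partial\Omega|+C\varepsilon .$$
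Choosing $\alpha_k\in[0,\alpha_0]$ gives the matching lower bound, with $-\frac12\varpi$. The sequence and $\varepsilon$ were arbitrary, so Theorem C follows. Corollary D follows because $\frac14-\frac16=\frac1{12}$. ∎
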